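# The Zilber–Pink conjecture for non-complete curves in $\mathcal A_g$ and other simple Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Zilber–Pink conjecture for every non-complete Hodge generic curve over $\overline{\mathbb Q}$ in a Shimura variety of abelian type with $\mathbb Q$-simple adjoint group. In particular, in a degenerating Hodge generic one-parameter family of abelian varieties of dimension $g\ge3$, all but finitely many fibres have Hodge group $\mathrm{Sp}_{2g}$. The main step is a height bound for non-generic fibres, obtained from a form of Runge's method on level covers. The general theorem uses the recent zero-free half-plane for Dedekind zeta functions. For $\mathcal A_g$ that input is needed in only one case.

## 1. Introduction

Pila and Tsimerman [PT] proved the André–Oort conjecture for $\mathcal A_2$. It has since been proved for $\mathcal A_g$ [Ts] and in general [PST]. The Zilber–Pink conjecture, which contains it, is open even for curves. It predicts that a Hodge generic curve in a Shimura variety has only finitely many points on special subvarieties of codimension at least 2.

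### Previous results

The best results I know of for curves in $\mathcal A_g$ with $g\ge3$ are as follows.

* Daw and Orr [DO] use André's G-function method [An1]. They prove large Galois orbits for points with extra endomorphisms, provided that the family degenerates to a torus (toric rank $g$). They deduce finiteness of the simple fibres with extra endomorphisms of Albert type I or II.
* Papas [Pa1] and Urbanik [Ur] allow some partial degenerations, for restricted classes of fibres such as those with a CM factor.
* Finiteness among points of *bounded degree* is due to Cadoret and Tamagawa [CaT]; see also [EEHK].

For curves in $Y(1)^3$, Papas [Pa2] recently proved the conjecture, completing work of Habegger and Pila [HP1]. I understand that the case of curves in $\mathcal A_2$ has been announced by OpenAI, and I claim no novelty for Theorem A in that case.

### New results

**Theorem A.** *Let $\mathrm{Sh}$ be a connected Shimura variety of abelian type with $\mathbb Q$-simple adjoint group. Let $C\subset\mathrm{Sh}$ be a closed irreducible Hodge generic curve over $\overline{\mathbb Q}$ which is not complete. Then only finitely many points of $C$ lie on special subvarieties of codimension at least 2.*

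This covers $\mathcal A_g$, Hilbert modular varieties and moduli spaces of polarised K3 surfaces. Every type of degeneration is allowed. So is every special subvariety, whether of PEL type or not.

**Corollary.** *Let $A\to S$ be an abelian scheme of relative dimension $g\ge3$ over a smooth irreducible curve over $\overline{\mathbb Q}$, with generic Hodge group $\mathrm{Sp}_{2g}$. Suppose that it fails to have potentially good reduction at some point at infinity. Then all but finitely many complex fibres have Hodge group $\mathrm{Sp}_{2g}$.*

For example, let $f\in\overline{\mathbb Q}[x]$ be squarefree of degree $2g\ge6$. Then the Jacobian of $y^2=f(x)(x-t)$ has endomorphism ring $\mathbb Z$ for all but finitely many $t\in\mathbb C$. This is the family studied in [EEHK]. Its monodromy is Zariski dense, and its degenerations have toric rank 1.

For a principally polarised abelian variety $A$, let $\mathfrak h$ be the Lie algebra of its Hodge group and put $\mathfrak h_{\mathbb Z}=\mathfrak h\cap\operatorname{End}H_1(A,\mathbb Z)$. Define
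$$\Delta(A)=|\det(\operatorname{tr}X_iX_j)|,\qquad (X_i)\text{ a basis of }\mathfrak h_{\mathbb Z}.$$

**Theorem B (large Galois orbits).** *Let $A\to S$ be a principally polarised abelian scheme over a smooth geometrically irreducible curve over a number field $K$. Suppose that the derived group $\mathbf G$ of the generic Hodge group is almost $\mathbb Q$-simple. Suppose also that the local monodromy at some point at infinity has infinite order. Fix a Weil height $h$ on $S$. There are $c,\kappa$ such that*
$$\max\{h(s),\ \Delta(A_s),\ |\operatorname{disc}\operatorname{End}A_s|\}\le c\,[K(s):K]^\kappa$$
*for every $s\in S(\overline{\mathbb Q})$ whose Hodge group does not contain $\mathbf G$.*

We call such points $s$ *exceptional*. They include the intersections with special divisors, such as Humbert surfaces. That case was left open in [DO] even for toric rank $g$.

**Theorem C.** *If $A$ is a principally polarised abelian variety of dimension $g$ over a number field $k$, with stable Faltings height $h_F(A)$, then*
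$$\Delta(A)\le\max\{2,[k:\mathbb Q],h_F(A)\}^{\kappa(g)}.$$

### One recent input

We use the following result of Cureton and Thorner [CuT, Theorem 1.1], which extends OpenAI's quasi-Riemann hypothesis.

> **(Z)** For every number field $F$, the function $\zeta_F$ has no zero with real part greater than $31/32$.

It is a 2026 preprint accompanied by a Lean formalisation, and I have not checked it. Any fixed zero-free half-plane would suffice. It is used only in §6.2. In §6.3 we prove:

**Complement.** *For $\mathbf G=\mathrm{Sp}_{2g}$ with $g\ge2$, Theorems A and B and the Corollary hold without (Z) in each of the following cases.*

1. *Some degeneration has toric rank at least 2.*
2. *The toric rank is arbitrary, and one omits the points at which $\operatorname{End}A_s\otimes\mathbb Q$ is a totally real field other than $\mathbb Q$.*

In particular, finiteness of the non-simple fibres does not depend on (Z). Neither does Theorem C. The method does not treat complete curves, or products such as $Y(1)^n$.

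### Method

The height of $s$ is the sum, over all places, of its proximity to the degenerate fibre. Each place of proximity singles out a space of vanishing cycles in $A_s[m]$. If the height is large, these spaces equidistribute (§4). This is a quantitative form of Weil's decomposition theorem, in the spirit of Sprindžuk and Bombieri [Bo].

When $s$ is exceptional, equidistribution forces almost all of the height onto $O([K(s):K])$ places. On the other hand, each prime $\ell$ at which Galois acts intransitively on the spaces of vanishing cycles gives a non-trivial event on these places. The events are almost pairwise independent, and a small probability space cannot carry many such events (§5).

I take the use of a degenerate fibre from André and Daw–Orr, and the use of Runge's method on level covers from Bilu–Parent [BP]. The final count follows the Pila–Zannier strategy, as in [PT, HP2, DR].

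## 2. Set-up

Fix $\overline{\mathbb Q}\subset\mathbb C$.

### 2.1 Hodge groups

Let $\mathbf H$ be the Hodge group of a principally polarised $A$. The Mumford–Tate group is $\mathbb G_m\mathbf H$. The complex structure $J$ lies in $\mathfrak h_{\mathbb R}$, and the Hodge inner product on $\mathfrak h_{\mathbb R}$ is $-\operatorname{tr}(XJYJ^{-1})$. So $\Delta(A)$ is the squared covolume of $\mathfrak h_{\mathbb Z}$ in the Hodge metric. The smallest special subvariety through $A$ has dimension $\dim\mathfrak h^{-1,1}$.

Hodge classes on abelian varieties are absolute Hodge [De]. We use two consequences.

* The dimensions of $\mathfrak h$ and $\mathfrak h^{-1,1}$ are unchanged by Galois conjugation of $A$.
* If $A$ and all points of $A[3]$ are defined over $k$, then $\operatorname{Gal}(\overline{\mathbb Q}/k)$ acts on every $T_\ell A$ through $(\mathbb G_m\mathbf H)(\mathbb Q_\ell)$. Indeed, it acts on each lattice of Hodge classes through a finite group which is trivial modulo 3, hence trivial.

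### 2.2 The family

Let $A\to S$ be as in Theorem B, and let $\bar S$ be the smooth completion of $S$. We may enlarge $K$ and replace $S$ by an affine open subset of a finite cover. So we may assume that $A[3]$ is constant and that the local monodromy at some $s_0\in\bar S(K)$ is $1+N$, with $N\ne0$ and $N^2=0$. Put $W=\operatorname{im}N$. Its dimension $r$ is the toric rank.

Let $\Pi\subset\mathrm{Sp}_{2g}(\mathbb Z)$ be the monodromy group and $\Pi_m$ its image modulo $m$. The identity component of the Zariski closure of $\Pi$ is normal in $\mathbf G$ [An2] and non-trivial, so it equals $\mathbf G$.

After a further cover, $\Pi$ lies in the image of $\tilde{\mathbf G}(\mathbb Q)$, where $\tilde{\mathbf G}$ is the simply connected cover. This is possible because $\Pi$ is finitely generated and the cokernel of $\tilde{\mathbf G}(\mathbb Q)\to\mathbf G(\mathbb Q)$ is abelian of finite exponent. Strong approximation [No] then gives $\ell_0$ such that, for distinct primes $\ell,\ell'\ge\ell_0$,
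$$\Pi_\ell=\text{the image of }\tilde{\mathbf G}(\mathbb F_\ell),\qquad \Pi_{\ell\ell'}=\Pi_\ell\times\Pi_{\ell'}.\tag{1}$$
We shall enlarge $\ell_0$ several times, independently of $s$. A *level* is a prime $\ell\ge\ell_0$ or a product of two distinct such primes.

By Riemann–Roch, choose $x\in K(\bar S)$ whose only zero is $s_0$, of order $k_0$. For $s\in S(\overline{\mathbb Q})$ put
$$\xi=x(s),\qquad h=\max\{2,h(\xi)\},\qquad d=\max\{2,[K(s):K]\},\qquad\Gamma_s=\operatorname{Gal}(\overline{\mathbb Q}/K(s)).$$
Every Weil height of $s$ is $O(h)$, and so is $h_F(A_s)$. We identify $H_1(A_s,\mathbb Z)$ with $\mathbb Z^{2g}$ along a path. The Hodge group $\mathbf H_s$ then lies in the generic Hodge group. Implied constants depend only on the family.

## 3. The discriminant of the Hodge group

Put $n=2g$. For a tuple of matrices write $\delta(X)=\det(\operatorname{tr}X_iX_j)$.

Let $\mathfrak t_0\subset\mathbb Q^n$ be a subspace. A Lie algebra $\mathfrak l\subset\mathfrak{gl}_n$ in characteristic zero has *type $\mathfrak t_0$* if, over an algebraic closure, every $X\in\mathfrak l$ satisfies two conditions:

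* its eigenvalues, in some order, form a vector in the span of $\mathfrak t_0$;
* its centraliser in $\mathfrak l$ has dimension at least $\dim\mathfrak t_0$.

Both conditions are Zariski closed. A maximal torus of a complex Mumford–Tate group is generated by cocharacters with weights in $\{0,1\}$. Hence finitely many types, depending only on $g$, cover all the algebras $\mathfrak h$.

**Lemma 3.1.** *Given $\mathfrak t_0$, there are positive integers $c,j$ with the following property for every prime $p$. Let $\mathfrak l\subset\mathfrak{gl}_n(\mathbb Q_p)$ have type $\mathfrak t_0$, and let $(X_i)$ be a basis of $\mathfrak l\cap M_n(\mathbb Z_p)$. Let $\gamma_1,\dots,\gamma_b\in\mathrm{GL}_n(\mathbb Z_p)$ normalise $\mathfrak l$ and form a basis of an associative $\mathbb Q_p$-algebra $B\supset\mathfrak l$. Then $\delta(X)$ divides $c\,\delta(\gamma)^j$ in $\mathbb Z_p$.*

*Proof.* We first show, over an algebraically closed field of characteristic zero, that $\delta(\gamma)\ne0$ implies $\delta(X)\ne0$.

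Let $\mathfrak n$ be the largest ideal of $\mathfrak l$ consisting of nilpotent matrices. It is normalised by the $\gamma_i$, so $\mathfrak nB=B\mathfrak n$. Engel's theorem gives $(\mathfrak nB)^n=0$, so $\operatorname{tr}(\mathfrak nB)=0$. Since $\mathfrak n\subset B$ and $\delta(\gamma)\neq0$, we get $\mathfrak n=0$.

Thus $\mathfrak l$ acts faithfully on the semisimplification of the standard module. So $\mathfrak l$ is reductive, and a Cartan subalgebra $\mathfrak t$ embeds in the diagonal matrices by this action. The first type condition puts $\mathfrak t$ inside a coordinate permutation of the span of $\mathfrak t_0$. The second forces equality.

The form $\sum x_i^2$ is non-degenerate on a subspace defined over $\mathbb Q$. So the radical of the trace form on $\mathfrak l$ is an ideal meeting $\mathfrak t$ trivially, and it is therefore zero.

Now fix the lengths of the two tuples and a maximal minor $\mu$ of the coordinate matrix of $(X_i)$. Put $u=\mu\,\delta(\gamma)\prod\det\gamma_i$. In the affine variety $u\ne0$, the algebraic hypotheses of the lemma define a closed subvariety over $\mathbb Q$. We have shown that $\delta(X)$ has no zero on it. By the Nullstellensatz, $\delta(X)f=cu^j$ there, for some integer polynomial $f$ and positive integers $c,j$.

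For the given $p$-adic tuple, the $\det\gamma_i$ are units, and so is some minor $\mu$. There are finitely many choices of lengths and minors, so the lemma follows. ∎

*Proof of Theorem C.* After an extension of bounded degree, $A[3]$ is rational over $k$. Put $H=\max\{2,[k:\mathbb Q],h_F(A)\}$. We use the following results, with constants depending only on $g$.

* Let $R_p$ be the $\mathbb Z_p$-span of the Galois image in $\operatorname{End}T_pA$. Then $B_p=R_p\otimes\mathbb Q$ is semisimple and is the commutant of $\operatorname{End}A$ [Fa].
* Any two abelian varieties $k$-isogenous to $A^n$ are linked by a $k$-isogeny of degree at most $H^{O(1)}$ [MW2; GR, Theorem 1.4].
* $|\operatorname{disc}\operatorname{End}A|\le H^{O(1)}$ [MW1].

For $p\mid\Delta(A)$, choose a maximal order $O_p\supset R_p$ of $B_p$. Identify $V_p(A^n)$ with $\operatorname{End}(V_pA)$, on which Galois acts by left multiplication. The submodule $B_p$ has a $B_p$-stable complement. Choose an $O_p$-stable lattice $L_p$ in that complement.

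The lattices $O_p\oplus L_p$ and $R_p\oplus L_p$, for $p\mid\Delta(A)$, define two abelian varieties $k$-isogenous to $A^n$. Take a $k$-isogeny from the first to the second, of degree $b\le H^{O(1)}$. Its image in $R_p\oplus L_p$ is $O_p$-stable and contains $(b,0)$. Hence
$$bO_p\subset R_p\qquad\text{for all }p\mid\Delta(A).$$

The algebras $B_p$ and $\operatorname{End}A\otimes\mathbb Q_p$ have the same centre and opposite Brauer classes. The formula for the discriminant of a maximal order therefore gives
$$\prod_p|\operatorname{disc}O_p|_p^{-1}\ll|\operatorname{disc}\operatorname{End}A|^{O(1)}.$$
Here the change from reduced traces to traces on $V_pA$ costs a bounded factor, supported on the primes $p\le n$. It follows that $\prod_{p\mid\Delta(A)}|\operatorname{disc}R_p|_p^{-1}\le H^{O(1)}$.

By Nakayama's lemma, $R_p$ has a basis of elements of the Galois image. These normalise $\mathfrak h\otimes\mathbb Q_p$ by §2.1. Also $\mathfrak h\subset B_p$, because $\mathfrak h$ commutes with $\operatorname{End}A$. Lemma 3.1 now gives $\Delta(A)\le H^{O(1)}$. ∎

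Return to the family. Cover $S(\mathbb C)$ by finitely many *charts*. Each is a closed coordinate disc, or a sector in a punctured disc at infinity with an algebraic parameter $q$. Fix a branch of the period map on each chart.

By the nilpotent orbit theorem and the norm estimates [Sc], these branches are definable in $\mathbb R_{\rm an,exp}$. Moreover the Hodge norm differs from the standard norm by a factor $O(1+|\log|q||)$ on a sector, and $O(1)$ on a disc. By Liouville's inequality this factor is $O(dh)$ at an algebraic point. Theorem C therefore bounds the standard covolume of $\mathfrak h_{s,\mathbb Z}$, and Minkowski's second theorem gives:

**Corollary 3.2.** *In any chart containing $s\in S(\overline{\mathbb Q})$, the lattice $\mathfrak h_{s,\mathbb Z}\subset M_{2g}(\mathbb Z)$ has a basis with entries of size at most $(dh)^{O(1)}$.*

## 4. Equidistribution of vanishing cycles

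In this section $s\in S(\overline{\mathbb Q})$ is arbitrary.

A *place* is an embedding $w:\overline{\mathbb Q}\to\mathbb C_p$, where $p\le\infty$ and $\mathbb C_\infty=\mathbb C$. For each $p$, give these embeddings their Galois-invariant probability measure. The product formula reads $\int\log|a|_w\,dw=0$. Hence, when $h>2$,
$$d\nu=h^{-1}\log^+|\xi|_w^{-1}\,dw$$
is a probability measure on the set of places.

Let $m$ be a level. Let $S_m\to S_{\overline{\mathbb Q}}$ be the connected Galois cover with group $\Pi_m$ which trivialises $A[m]$. The function $x$ has degree $n=k_0|\Pi_m|$ on $S_m$. Its zeros, which we call *cusps*, all have order $e=k_0m$. There are $n/e$ cusps, and $\Pi_m$ permutes them transitively.

**Lemma 4.1.** *The field $\overline{\mathbb Q}(S_m)$ has a generator $y$ over $\overline{\mathbb Q}(x)$ whose monic minimal polynomial $P$ has coefficients in $\overline{\mathbb Q}[x]$, and has degree and logarithmic height at most $m^{O(1)}$.*

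*Proof.* Embed $A$ in a projective space over $S$ by a symmetric relatively very ample bundle. By the Silverman–Tate theorem [Si], the canonical and Weil heights on $A_s$ differ by $O(h)$. So every torsion point of $A_s$ has Weil height $O(h)$, whatever its order.

The field $\overline{\mathbb Q}(S_m)$ is generated over $\overline{\mathbb Q}(x)$ by a fixed function on $S$ and the coordinate ratios of $2g$ torsion sections. Some combination $y_0$ of these, with integer coefficients in $[0,n^2]$, is a generator. For all but finitely many $Q\in S_m(\overline{\mathbb Q})$ we then have
$$h(y_0(Q))\ll h(x(Q))+\log m.$$
Letting the height tend to infinity shows that $\deg y_0\ll n$.

The irreducible equation $P_0(x,y_0)=0$ thus has degree $O(n)$. By Bézout's theorem, it is determined up to a scalar by its vanishing at $O(n^2)$ points of the curve. Choose these points with $x$ a root of unity, so that they have height $O(\log m)$. Cramer's rule gives $h(P_0)\le m^{O(1)}$.

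Scale $P_0$ so that one coefficient is 1. Take $y=a(x)y_0$, where $a$ is the leading coefficient of $P_0$ in $y_0$. ∎

Let $B_m$ be the integral closure of $\overline{\mathbb Q}[x]$ in $\overline{\mathbb Q}(S_m)$. A *branch* is a $\overline{\mathbb Q}$-algebra map $\beta:B_m\to\overline{\mathbb Q}[[z]]$ with $x\mapsto z^e$. There are $n$ branches. The $e$ branches at a given cusp differ by substitutions $z\mapsto\omega z$ with $\omega^e=1$.

The series $\beta(y)=\sum a_{\beta,j}z^j$ are the roots of $P(z^e,\cdot)$. The quantitative Eisenstein theorem [BB] gives numbers $R_w\ge1$ with $|a_{\beta,j}|_w\le R_w^{j+1}$, such that $\int\log R_w\,dw$ is polynomially bounded in the degree and height of this equation. Thus
$$|a_{\beta,j}|_w\le R_w^{j+1},\qquad\int\log R_w\,dw\le m^{O(1)}.\tag{2}$$

Call $w$ *$m$-admissible* if $|\xi|_w<1$ and every series $\beta(b)$, for $b\in B_m$, has $w$-adic radius of convergence greater than $|\xi|_w^{1/e}$. The set of these series is stable under $\operatorname{Gal}(\overline{\mathbb Q}/K)$, so admissibility is $\Gamma_s$-invariant.

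Let $D(x)$ be the discriminant of $P$. Then $B_m\subset D^{-1}\overline{\mathbb Q}[x,y]$. So $w$ is admissible whenever $|\xi|_w$ is less than $R_w^{-e}$ and less than $|\alpha|_w$ for every non-zero root $\alpha$ of $D$. Therefore
$$\nu\{w\text{ not }m\text{-admissible}\}\le m^{O(1)}/h.\tag{3}$$

Assume from now on that $h$ exceeds a sufficiently large fixed power of $m$. Then $D(\xi)\ne0$ and $x^{-1}(\xi)\subset S$. Choose $\zeta\in\overline{\mathbb Q}$ with $\zeta^e=\xi$, and a point $\tilde s\in S_m$ above $s$.

Let $w$ be admissible. Summing the $n$ branches $w$-adically at $z=\zeta$ gives the $n$ distinct points above $w(\xi)$. So exactly one branch $\beta_w$ gives $w(\tilde s)$. Let $\mathfrak q(w)$ be its cusp.

The branch $\beta_w$ restricts to a point $\iota_w\in S(\overline{\mathbb Q}((t)))$, where $t=z^m$. Evaluation at $\zeta$ gives an isomorphism
$$A_{\iota_w}[m]\big(\overline{\mathbb Q}((z))\big)\xrightarrow{\ \sim\ }A_s[m].\tag{4}$$
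Define $N_{w,m}\in\operatorname{End}A_s[m]$ so that the substitution $z\mapsto\exp(2\pi i/m)z$ acts as $1+N_{w,m}$. In other words, $1+N_{w,m}$ is the inertia generator of $\mathfrak q(w)$, read in the fibre at $\tilde s$. So $N_{w,m}$ lies in the $\Pi_m$-conjugacy class $\mathcal C_m$ of $N$ modulo $m$.

By (4), $N_{w,m}$ does not depend on $\tilde s$ or $\zeta$. If $\ell\mid m$, then $w$ is $\ell$-admissible and $N_{w,m}$ reduces to $N_{w,\ell}$. Applying $\sigma\in\Gamma_s$ to the coefficients of the series and to $\zeta$ gives
$$\sigma\,N_{w\circ\sigma,m}\,\sigma^{-1}=\chi(\sigma)N_{w,m},\tag{5}$$
where $\chi$ is the cyclotomic character.

**Proposition 4.2.** *There are $\theta>0$ and $h_0$ such that, for $h\ge h_0$, every level $m\le h^\theta$ and every $\Sigma\subset\mathcal C_m$,*
$$\Big|\nu\{w\ m\text{-admissible}:N_{w,m}\in\Sigma\}-\frac{|\Sigma|}{|\mathcal C_m|}\Big|\le h^{-\theta}.$$

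*Proof.* Fix a cusp $\mathfrak q$, and let $\nu_{\mathfrak q}$ be the measure of the set of admissible $w$ with $\mathfrak q(w)=\mathfrak q$. We claim that there is a constant $\kappa\ge1$ such that, for every integer $M\ge2$,
$$\nu_{\mathfrak q}\le\frac en+\frac{m^\kappa}{M}+\frac{(mM)^\kappa}{h}.\tag{6}$$

Put $T=Mn-1$. Choose a non-zero polynomial $Q$, of degree less than $M$ in $x$ and less than $n$ in $y$, such that $Q(z^e,\beta(y))=O(z^T)$ for one branch $\beta$ at $\mathfrak q$. The same then holds for every branch at $\mathfrak q$. By (2) and Cramer's rule, we can take $h(Q)\le(mM)^{O(1)}$.

Put $\eta=y(\tilde s)$. Since $P(\xi,\eta)=0$, we have $h(\eta)\le m^{O(1)}h$. If $Q(\xi,\eta)=0$, then $\xi$ is a root of the non-zero resultant of $P$ and $Q$. In that case $h\le(mM)^{O(1)}$, and (6) is trivial.

Suppose that $Q(\xi,\eta)\ne0$. Write $[a]_w=a$ at archimedean places and $[a]_w=1$ otherwise. At every place,
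$$|Q(\xi,\eta)|_w\le[Mn]_w\|Q\|_w\max(1,|\xi|_w)^M\max(1,|\eta|_w)^n.$$
If $\mathfrak q(w)=\mathfrak q$ and $|\zeta|_w<([4]_wR_w)^{-1}$, summing the series gives the better bound
$$|Q(\xi,\eta)|_w\le[2Mn]_w\|Q\|_w\,([2]_wR_w)^{T+n}\,|\xi|_w^{T/e}.$$
By (2), the remaining places with $\mathfrak q(w)=\mathfrak q$ have $\nu$-measure at most $m^{O(1)}/h$. The product formula now gives
$$\frac Te\,\nu_{\mathfrak q}\,h\le Mh+n\,h(\eta)+(mM)^{O(1)}.$$
This proves (6).

Take $M=\lceil h^{1/(2\kappa)}\rceil$. Then $\nu_{\mathfrak q}\le e/n+m^{O(1)}h^{-1/(2\kappa)}$ for each of the $n/e$ cusps. By (3), the sum of the $\nu_{\mathfrak q}$ is at least $1-m^{O(1)}/h$. Hence
$$\sum_{\mathfrak q}|\nu_{\mathfrak q}-e/n|\le m^{O(1)}h^{-1/(2\kappa)}.$$
The map from cusps to $\mathcal C_m$ is $\Pi_m$-equivariant, so its fibres have equal size. The proposition follows for small $\theta$. ∎

## 5. The Runge argument

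Enlarge $K$ so that the $k_0$ points $\iota\in S(\overline{\mathbb Q}((t)))$ with $x=t^{k_0}$ are defined over $K((t))$. Spread $A\to S$ out to an abelian scheme over an affine $\mathcal O_K[1/M_0]$-scheme of finite type. By Eisenstein's theorem, we can choose $M_0$ so that every $\iota$ is defined over $\mathcal O_K[1/M_0][[t]][1/t]$.

**Lemma 5.1.** *Let $w$ be an $\ell$-admissible place above a prime $p\nmid M_0\ell$. Then $N_{w,\ell}\in\mathfrak h_{s,\mathbb Z}\otimes\mathbb F_\ell$.*

*Proof.* Let $\mathcal O\subset\mathbb C_p$ be the ring of integers of the completed maximal unramified extension of $w(K)\mathbb Q_p$. The point $\iota_w$ gives an abelian scheme over $\mathcal O[[t]][1/t]$.

Its $\ell^j$-torsion is finite étale. The divisor $t=0$ has generic characteristic zero, and inertia along it is generated by $1+N$, whose order modulo $\ell^j$ divides $\ell^j$. So the torsion becomes unramified along this divisor after adjoining $t^{1/\ell^j}$. By purity, it extends to a finite étale cover of the strictly henselian regular ring $\mathcal O[[t^{1/\ell^j}]]$. It is therefore constant over that ring.

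Specialise $t$ to $t_0=w(\zeta)^\ell$, and choose compatible $\ell$-power roots of $t_0$ beginning with $w(\zeta)$. This identifies $T_\ell A_{\iota_w}$ with $T_\ell A_s$ and lifts (4). It carries geometric inertia to $1+\tilde N$, where $\tilde N^2=0$ and $\tilde N$ reduces to $N_{w,\ell}$.

Let $L=\operatorname{Frac}(\mathcal O)(t_0)$, which contains $w(K(s))$. An element $\sigma\in\operatorname{Gal}(\bar L/L)$ acts on $T_\ell A_s$ as $1+a(\sigma)\tilde N$, where $a$ is the $\mathbb Z_\ell$-valued Kummer character of $t_0$. Since $L$ is discretely valued and $0<|t_0|<1$, this character is non-zero.

By §2.1, the Mumford–Tate group contains $1+a\tilde N$ for some $a\neq0$. So its Lie algebra contains $\tilde N$. As $\tilde N$ is integral of trace zero, it lies in $\mathfrak h_{s,\mathbb Z}\otimes\mathbb Z_\ell$. ∎

**Lemma 5.2.** *There is $c_1$ with the following property. If $s$ is exceptional and $h$ is large, then there is a set $\mathcal B$ of places, consisting of at most $c_1d$ orbits of $\Gamma_s$, with $\nu(\mathcal B)=1-O(h^{-\theta})$.*

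*Proof.* Choose a prime $\ell\in[h^\theta/2,h^\theta]$. Let $\mathcal B$ consist of the places above $\infty$ and above the primes dividing $M_0\ell$. For each $p$, the places above $p$ form $[K(s):\mathbb Q]$ orbits. So $\mathcal B$ has $O(d)$ orbits.

Write the generic Hodge Lie algebra as $\mathfrak g\oplus\mathfrak z$, with $\mathfrak g=\operatorname{Lie}\mathbf G$ and $\mathfrak z$ central. The $\Pi$-conjugates of $N$ span a non-zero ideal of $\mathfrak g$, hence all of $\mathfrak g$. For $\ell\ge\ell_0$, the decomposition holds over $\mathbb Z_\ell$ and these conjugates span $\mathfrak g$ modulo $\ell$.

The projection of $\mathfrak h_s$ to $\mathfrak g$ is not onto, since otherwise $[\mathfrak h_s,\mathfrak h_s]=\mathfrak g$. Hence some linear form $\varphi$ over $\mathbb F_\ell$ vanishes on $\mathfrak h_{s,\mathbb Z}\otimes\mathbb F_\ell$ but not on all of $\mathcal C_\ell$.

The function $\gamma\mapsto\varphi(\gamma N\gamma^{-1})$ is a polynomial of degree at most 2 which is not identically zero on $\mathbf G_{\mathbb F_\ell}$. This variety is geometrically irreducible of bounded degree, so the function has $O(\ell^{\dim\mathbf G-1})$ rational zeros. By (1), $|\Pi_\ell|\gg\ell^{\dim\mathbf G}$. Thus $\varphi$ vanishes on a proportion $O(1/\ell)$ of $\mathcal C_\ell$.

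By Lemma 5.1, $\varphi(N_{w,\ell})=0$ for every admissible $w\notin\mathcal B$. Now apply Proposition 4.2. ∎

Let $\mathcal F_\ell$ be the $\Pi_\ell$-orbit of the subspace $W\bmod\ell$ of $A_s[\ell]$. Call a prime $\ell\ge\ell_0$ *intransitive for $s$* if $\mathcal F_\ell$ is not contained in a single $\Gamma_s$-orbit.

**Proposition 5.3.** *If $s$ is exceptional and has more than $c_1d$ intransitive primes up to $L$, then $h\le L^{O(1)}$.*

*Proof.* We may assume that $h$ is large and $L^2\le h^\theta$. For each intransitive $\ell\le L$, choose a non-empty proper subset $\Sigma_\ell\subset\mathcal F_\ell$ cut out by a $\Gamma_s$-orbit. Put $p_\ell=|\Sigma_\ell|/|\mathcal F_\ell|$. Define
$$f_\ell(w)=\frac{\mathbf 1_{\Sigma_\ell}(\operatorname{im}N_{w,\ell})-p_\ell}{\sqrt{p_\ell(1-p_\ell)}}$$
if $w$ is $\ell$-admissible, and $f_\ell(w)=0$ otherwise. Then $|f_\ell|\le L^{O(1)}$.

By (1), $\mathcal C_{\ell\ell'}=\mathcal C_\ell\times\mathcal C_{\ell'}$ for $\ell\ne\ell'$. Proposition 4.2 at the levels $\ell$ and $\ell\ell'$, together with Lemma 5.2, gives
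$$\int_{\mathcal B}f_\ell f_{\ell'}\,d\nu=\delta_{\ell\ell'}+O(L^{O(1)}h^{-\theta}).$$

By (5), each $f_\ell$ is $\Gamma_s$-invariant. So the restrictions to $\mathcal B$ lie in a vector space of dimension at most $c_1d$, and their Gram matrix is singular. This matrix has at most $L$ rows. It must therefore differ from the identity by at least $1/L$ in some entry. Hence $h^\theta\le L^{O(1)}$. ∎

## 6. Intransitive primes and the proof of Theorem B

### 6.1 A criterion

By Jacobson–Morozov, the filtration $W\subset W^\perp=\ker N$ is defined by a cocharacter of $\mathbf G$. So the stabiliser of $W$ is a parabolic $\mathbb Q$-subgroup, and $\mathcal F=\mathbf G\cdot W$ is a flag variety. By (1) and Lang's theorem, $\mathcal F_\ell=\mathcal F(\mathbb F_\ell)$ for $\ell\ge\ell_0$.

The centre of the generic Hodge group commutes with all conjugates of $N$. So $\mathbf H_s$ acts on $\mathcal F$ through $\mathbf G^{\rm ad}$.

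**Lemma 6.1.** *If $s$ is exceptional, then $\mathbf H_s(\mathbb C)$ is not transitive on $\mathcal F(\mathbb C)$.*

*Proof.* Write $\mathbf G^{\rm ad}_{\mathbb R}=\prod G_i$ with absolutely simple factors, and $\mathcal F_{\mathbb R}=\prod G_i/P_i$. By $\mathbb Q$-simplicity, $N$ has a non-zero component in each factor. So each $P_i$ is a proper real parabolic, and each $G_i$ is non-compact of Hermitian type.

Suppose that $\mathbf H_s$ is transitive, and let $H_i$ be its image in $G_i$. The Hodge cocharacter gives a non-trivial minuscule cocharacter of $H_{i,\mathbb C}$.

By Onishchik's theorem [On], a proper connected subgroup of a complex simple adjoint group is transitive on a non-trivial flag variety in only three cases, up to isomorphism. None can occur for $H_i\subset G_i$.

* $\mathrm{PSp}_{2j}\subset\mathrm{PGL}_{2j}$ on $\mathbb P^{2j-1}$, with $j\ge2$. Here $G_i$ is a unitary group. Its real parabolics have types invariant under the diagram involution, and $\mathbb P^{2j-1}$ does not.
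* $G_2\subset\mathrm{SO}_7$ on a quadric. The group $G_2$ has no non-trivial minuscule cocharacter.
* $\mathrm{SO}_{2j-1}\subset\mathrm{PSO}_{2j}$ on a family of isotropic $j$-planes, with $j\ge3$. The minuscule cocharacter of $\mathrm{SO}_{2j-1}$ has weights $(1,0,\dots,0,-1)$, so $G_i=\mathrm{PSO}(2,2j-2)$. This group has no real isotropic $j$-plane.

So $H_i=G_i$ for all $i$. Since $s$ is exceptional, $\mathbf H_s$ does not surject onto $\mathbf G^{\rm ad}$. By Goursat's lemma, its image in some product of two factors is the graph of an isomorphism.

But a simple group $G$ is not transitive on $G/P\times G/P'$ for proper standard parabolics $P,P'$. The highest root belongs to both unipotent radicals, so the orbit $G/(P\cap P')$ has smaller dimension than the product. ∎

**Lemma 6.2.** *Let $s$ be exceptional and $\ell\ge\ell_0$. If a Borel subgroup of $\mathbf H_{s,\mathbb Q_\ell}$ fixes a point of $\mathcal F(\mathbb Q_\ell)$, then $\ell$ is intransitive. This holds in particular if $\mathbf H_s$ splits over $\mathbb Q_\ell$.*

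*Proof.* Let $U$ be the fixed point. In the Plücker embedding, $Z=\mathbf H_s\cdot U$ is the orbit of a highest weight line. By Kostant's theorem it is cut out by quadrics. By Lemma 6.1, $Z\ne\mathcal F$. So some quadric over $\mathbb Q_\ell$ vanishes on $Z$ but not on $\mathcal F$.

Scale its class to be primitive in the degree two part of the homogeneous coordinate ring of $\mathcal F$ over $\mathbb Z_\ell$. Since $\mathcal F$ is fixed, the reduction is a non-zero section on the geometrically irreducible variety $\mathcal F_{\mathbb F_\ell}$ once $\ell_0$ is large. It vanishes at $O(\ell^{\dim\mathcal F-1})$ rational points, hence not on all of $\mathcal F_\ell$. It does vanish on the $\Gamma_s$-orbit of $U\bmod\ell$, because $\Gamma_sU\subset Z$ by §2.1.

The last assertion is the Borel fixed point theorem for split solvable groups. It applies because $\mathcal F$ is complete and has the rational point $W$. ∎

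### 6.2 Proof of Theorem B

Choose $X\in\mathfrak h_{s,\mathbb Z}$ with the largest possible number of distinct eigenvalues. This is the non-vanishing of a polynomial of bounded degree, namely a Hankel determinant in the traces of powers of $X$. So by Corollary 3.2 we can take $X$ with entries of size at most $(dh)^{O(1)}$.

The semisimple part of $X$ lies in the Lie algebra of a maximal $\mathbb Q$-torus $\mathbf T\subset\mathbf H_s$. By maximality, its eigenspaces are the weight spaces of $\mathbf T$. Hence $\mathbf T$ splits over the splitting field $F$ of the characteristic polynomial of $X$. This field satisfies
$$[F:\mathbb Q]\le(2g)!,\qquad\log|\operatorname{disc}F|\ll\log(dh).$$
By Lemma 6.2, every prime $\ell\ge\ell_0$ that splits completely in $F$ is intransitive.

The explicit formula [LO] and (Z) give
$$\sum_{\mathrm N\mathfrak p^j\le L}\log\mathrm N\mathfrak p=L+O\big(L^{31/32}\log L\cdot\log(L\,|\operatorname{disc}F|)\big).$$
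The field $F$ is Galois. So the terms not coming from first powers of completely split primes contribute $O(\sqrt L\log L+\log|\operatorname{disc}F|)$. There are therefore more than $c_1d$ intransitive primes up to some $L\le(d\log(dh))^{O(1)}$.

Proposition 5.3 gives $h\le(d\log(dh))^{O(1)}$, and hence $h\le d^{O(1)}$. Theorem C and [MW1] give the bounds for the two discriminants. ∎

### 6.3 Proof of the Complement

Let $\mathbf G=\mathrm{Sp}_{2g}$ with $g\ge2$. Then $\mathcal F_\ell$ is the set of all isotropic $r$-spaces. Put $E=\operatorname{End}A_s\otimes\mathbb Q$.

In each case we show that every prime $\ell\ge\ell_0$ not dividing $\Delta(A_s)$ is intransitive. By Theorem C this excludes only $O(\log dh)$ primes. So Proposition 5.3 gives $h\le d^{O(1)}$ as before, and §7 makes no further use of (Z).

*The case $r\ge2$.* For $\ell\ge5$, a subgroup of $\mathrm{GSp}_{2g}(\mathbb F_\ell)$ that is transitive on isotropic $r$-spaces contains $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ [LPS; GGP]. The image of $\Gamma_s$ does not contain this group. Indeed, it preserves the non-zero proper subspace $\mathfrak h_{s,\mathbb Z}\otimes\mathbb F_\ell$ of the irreducible adjoint module.

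*The case $r=1$, with $E$ not a totally real field.* Suppose that the Rosati involution is non-trivial. Take a primitive anti-invariant $\phi\in\operatorname{End}A_s$. Then $v\mapsto\langle v,\phi v\rangle$ is a non-zero quadratic form on $A_s[\ell]$, preserved by $\Gamma_s$ up to scalars. As $2g\ge3$, it has both isotropic and anisotropic lines.

If the involution is trivial, then $E$ is a product of at least two totally real fields. An abelian subvariety then gives a non-zero proper $\Gamma_s$-stable subspace of $A_s[\ell]$.

*The case $r=1$, with $E=\mathbb Q$.* Now $\mathbf H_s$ is semisimple and acts absolutely irreducibly. There are finitely many complex conjugacy classes of such groups. So the discriminant of the Killing form on $\mathfrak h_{s,\mathbb Z}$ is $\Delta(A_s)$ times one of finitely many non-zero rational numbers.

For $\ell\ge\ell_0$ not dividing $\Delta(A_s)$, the Killing form is thus perfect over $\mathbb Z_\ell$. A Lie algebra with perfect Killing form is the Lie algebra of an adjoint group scheme [Va]. By Lang's theorem and Hensel's lemma, $\mathbf H_s$ has a Borel subgroup over $\mathbb Q_\ell$. Its unique fixed line is rational, and Lemma 6.2 applies. ∎

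## 7. Proof of Theorem A

**Reduction to a family.** By the definition of abelian type, $\mathrm{Sh}$ has a finite cover in common with a connected Shimura variety of Hodge type, of sufficiently deep level. These covers preserve special subvarieties, their dimensions, and completeness.

After a finite cover and an isogeny, $C$ therefore carries a principally polarised abelian scheme $A\to S$ with $\mathbf G$ almost $\mathbb Q$-simple. If every local monodromy were finite, the map to $\mathrm{Sh}$ would extend to $\bar S$, and $C$ would be complete. So Theorem B applies.

Let $D$ be the Hermitian domain of $\mathbf G$ and $\check D$ its compact dual. We must show that only finitely many $s$ satisfy
$$\dim\mathfrak h_s^{-1,1}\le\dim D-2.\tag{7}$$
Such points are algebraic, because special subvarieties are defined over $\overline{\mathbb Q}$. They are exceptional, so $h\le d^{O(1)}$. By Northcott's theorem, it suffices to bound $d$.

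**Parameters.** Let $V=\mathbb Q^{2g}$ and fix $a=\dim\mathfrak h_s$. For $v\in\bigwedge^a\operatorname{End}V_{\mathbb C}$ put
$$Z_v=\{\tau\in\check D:\ v\in F^0_\tau\},$$
where $F^\bullet_\tau$ is the induced Hodge filtration. This is an algebraic family of closed subvarieties of $\check D$.

In a chart containing $s$, let $\tau_s$ be the period point, and let $v_s$ be the exterior product of a basis of $\mathfrak h_{s,\mathbb Z}$. By Corollary 3.2 and Theorem B, $v_s$ is an integer vector of size at most $d^{O(1)}$.

The vector $v_s$ has type $(0,0)$ at $\tau_s$. Points near $\tau_s$ have the form $\exp(Y)\tau_s$ with $Y\in\mathfrak g^{-1,1}$. Such a point lies in $Z_{v_s}$ exactly when $Yv_s=0$. In that case $Y$ normalises $\mathfrak h_{s,\mathbb C}$. Since $J\in\mathfrak h_{s,\mathbb R}$ and $[J,Y]$ is a non-zero scalar times $Y$, we get $Y\in\mathfrak h_s^{-1,1}$. So (7) gives
$$\dim_{\tau_s}Z_{v_s}\le\dim D-2.$$

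**Counting.** Let $\mathcal T\subset D$ be the union of the period images of the charts. The set
$$\mathcal Z=\{(v,\tau):\ v\text{ real},\ \tau\in\mathcal T\cap Z_v,\ \dim_\tau Z_v\le\dim D-2\}$$
is definable in $\mathbb R_{\rm an,exp}$. All conjugates of $s$ over $K$ satisfy (7). They give points of $\mathcal Z$ with $v$ integral of size at most $T=d^{O(1)}$. Since $S\to\mathcal A_g$ has fibres of bounded size, these points have $\gg d$ distinct values of $\tau$.

We use the Habegger–Pila form of the Pila–Wilkie theorem [HP2, Corollary 7.2]. For each $\varepsilon>0$ there is $c_\varepsilon$ with the following property. Suppose that the points of $\mathcal Z$ with $v$ rational of height at most $T$ have more than $c_\varepsilon T^\varepsilon$ values of $\tau$. Then $\mathcal Z$ contains a continuous path $(v_t,\tau_t)$ with $v_t$ semialgebraic and $\tau_t$ non-constant.

If $d$ is large, we obtain such a path. Let $B$ be the complex Zariski closure of $\{v_t\}$, so $\dim B\le1$. Some irreducible component $I$ of
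$$\{(v,\tau):v\in B,\ \tau\in Z_v\}$$
contains points of the path with uncountably many values of $\tau_t$. Looking at any one of them gives
$$\dim I\le1+(\dim D-2).$$
So the Zariski closure $Z$ of the projection of $I$ is a proper subvariety of $\check D$.

The inverse image of $Z$ in the universal cover of $S(\mathbb C)$ is an uncountable analytic subset, hence the whole cover. So $Z$ contains the full image of the period map. The Zariski closure of that image is stable under $\Pi$, hence under $\mathbf G(\mathbb C)$, and so it equals $\check D$. This is a contradiction. Thus $d$ is bounded. ∎

**Proof of the Corollary.** It remains to show that for $g\ge3$ every proper Hodge Lie algebra $\mathfrak h\subset\mathfrak{sp}_{2g}$ satisfies (7). Identify $\mathfrak{sp}^{-1,1}$ with the symmetric complex $g\times g$ matrices. The subspace $\mathfrak h^{-1,1}$ is proper, because $\mathfrak{sp}^{-1,1}$ and its conjugate generate $\mathfrak{sp}_{2g,\mathbb C}$. It is stable under the triple bracket $X\mapsto X\bar XX$.

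Suppose that it is a hyperplane $\operatorname{tr}(QX)=0$. By Takagi's factorisation, we may take $Q=\operatorname{diag}(q_i)$ with all $q_i\ge0$ and $q_1>0$. Let $X$ have entries 1 in the off-diagonal positions of the upper left $3\times3$ block, and 0 elsewhere. Then
$$\operatorname{tr}(QX)=0,\qquad\operatorname{tr}(QX\bar XX)=2(q_1+q_2+q_3)>0,$$
a contradiction. ∎
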